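\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tors}{\mathrm{tors}}

\title{The existence of a polynomial bound for the torsion of\\ elliptic curves over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Merel proved in 1996 that the order of the torsion subgroup of $E(K)$ is bounded in terms of $d$ alone, and it has been conjectured that the bound can be taken polynomial in $d$. We establish this conjecture: for every $\varepsilon>0$, the torsion subgroup has exponent $O_\varepsilon(d^{4+\varepsilon})$ and order $O_\varepsilon(d^{5+\varepsilon})$. Using Selberg's spectral gap, we show that distinct points of $X_1(N)$ of large and comparable height are almost orthogonal for the N\'eron--Tate pairing. For a point of small degree, this is incompatible with a linear relation among its Hecke translates that follows from a theorem of Kato.
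\end{abstract}

\section{Introduction}

For an elliptic curve $E$ over a number field $K$, let $E(K)_{\tors}$ be the finite group of $K$-rational torsion points. Mazur \cite{Mazur} classified these groups for $K=\Q$ in 1977, and Kamienny \cite{Kamienny} treated quadratic fields in 1992. Merel \cite{Merel} proved in 1996 that $|E(K)_{\tors}|$ is bounded by a function of $d=[K:\Q]$. Oesterl\'e and Parent obtained the following explicit estimates.

\begin{lemma}[\cite{DKSS,Parent}]\label{lem:known}
Suppose that $E(K)$ contains a point of prime power order $p^k>1$. Then $p\le(3^{d/2}+1)^2$ and $p^k\le129(5^d-1)(3d)^6$.
\end{lemma}

These estimates are exponential in $d$, and the bound they give for $|E(K)_{\tors}|$ is doubly exponential. The largest known examples have order about $d\log\log d$ \cite{Breuer}. The \emph{polynomial bound conjecture} asserts that $|E(K)_{\tors}|\le cd^{A}$ for absolute constants $c$ and $A$; see \cite{HS,CCS,CP18}.

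Polynomial bounds are known for several families. Hindry and Silverman \cite{HS} obtained $O(d\log d)$ when $j(E)$ is integral. Clark and Pollack obtained $O(d\log\log d)$ when $E$ has complex multiplication \cite{CP15}, and $O_\varepsilon(d^{5/2+\varepsilon})$ when $j(E)\in\Q$ \cite{CP18}. For arbitrary curves, the gonality bound of Abramovich \cite{Abramovich} and a theorem of Frey \cite{Frey} show that the modular curve $X_1(N)$ has only finitely many points of degree at most $cN^2$, but they do not exclude such points. Derickx and Stoll \cite{DS} bounded the prime orders linearly in $d$, assuming conjectures on the scarcity of newforms of unexpectedly high analytic rank. To our knowledge, no subexponential bound for all curves was known unconditionally, even for points of prime order.

Our use of the spectral gap is suggested by the solution by Liu and Feng \cite{LiuFeng} of the existence problem for symmetric cyclic Steiner quadruple systems. They need a $1$-factor in K\"ohler's graph of a prime $p$. The spectral gap of the congruence quotients of the modular group, which is uniform in $p$, confines a possible obstruction to small size, and arithmetic then excludes the small obstructions. Up to complex conjugation and the deletion of degenerate vertices, K\"ohler's graph is the dual graph of the Farey triangulation of $X_1(p)$. We apply the same spectral gap to the modular curve itself. Here the obstruction is a large negative height pairing between a point and the Hecke translates of its conjugates. The spectral gap gives a positivity property that confines the obstruction to translates of small degree, and an arithmetic argument excludes these.

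We obtain the following two theorems.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $c(\varepsilon)$ such that, for every elliptic curve $E$ over a number field $K$ of degree $d$, the group $E(K)_{\tors}$ has exponent at most $c(\varepsilon)d^{4+\varepsilon}$ and order at most $c(\varepsilon)d^{5+\varepsilon}$.
\end{theorem}

For $P\in Y_1(N)(\overline\Q)$, let $h(P)$ be the absolute logarithmic Weil height of $j(P)$. Let $\langle P,Q\rangle$ be the N\'eron--Tate pairing of the images of $P$ and $Q$ in the Jacobian, with a cusp as base point.

\begin{theorem}\label{thm:orthogonal}
There is an absolute constant $c$ with the following property. Let $N$ be a multiple of $35$, let $P,Q\in Y_1(N)(\overline\Q)$ be distinct, and put $H=h(P)+h(Q)+\log N$. Then
$$
-c\left(\frac H{\sqrt N}+\log N\right)\le\langle P,Q\rangle\le\frac{cH}{N^2},
\qquad
\langle P,P\rangle\ge\frac{h(P)}{13}-c\log N.
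$$
\end{theorem}

The proof uses neither formal immersions nor Merel's theorem, but it shares with \cite{Merel} the use of the factors of the Jacobian of analytic rank zero. Comparing upper and lower bounds for the height of a point on a modular curve is the strategy of Bilu and Parent \cite{BiluParent}. The closest earlier work we know is that of Parent \cite{ParentHeights}, who combined Arakelov theory with the winding quotient to bound, conditionally, the heights of quadratic points on $X_0(p)$. Selberg's theorem has been applied to gonality in \cite{Abramovich} and to Green functions in \cite{Bruin}. The lower bound for $\langle P,Q\rangle$ is an arithmetic counterpart of the multiplicity estimates along the diagonal used by Bakker and Tsimerman \cite{BT}.

In Section~\ref{sec:mumford} we make Mumford's inequality uniform in $N$. Section~\ref{sec:auxiliary} divides pairs of points into unrelated and related pairs, and the pairing is bounded from below for these two kinds in Sections~\ref{sec:unrelated} and~\ref{sec:related}. Both theorems are proved in Section~\ref{sec:existence}, and Section~\ref{sec:remarks} lists some remaining questions.

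\section{Mumford's method revisited}\label{sec:mumford}

Mumford \cite{Mumford65} bounded the pairing of two distinct points on a curve from above, using the positivity of their intersection. We carry this out on $X_1(N)$ with an error term of size about $(\log N)/N^2$.

From now on $35\mid N$. Implied constants are absolute unless stated otherwise. Let $Y=Y_1(N)$ be the curve over $\Q$ that classifies elliptic curves with a point of order $N$. Let $X$ be its compactification and $J$ the Jacobian of $X$. We write a point $P\in Y$ as $(E_P,P)$, using the same letter for the marked point. The function $j$ on $X$ has degree
$$
\nu=\frac{N^2}2\prod_{p\mid N}(1-p^{-2})\asymp N^2.
$$

We work over a number field $L$ over which all objects under discussion are defined. For a place $v$ of $L$, the absolute value $|\cdot|_v$ extends a standard one on $\Q$, and $d_v=[L_v:\Q_v]/[L:\Q]$. The symbol $O_v(\cdot)$ denotes a term that vanishes when $v$ is finite. The N\'eron--Tate pairing of disjoint divisors of degree zero is
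$$
\langle D,D'\rangle=-\sum_vd_v(D,D')_v,
$$
where N\'eron's local symbols are normalized by $(\operatorname{div}f,D')_v=-\log|f(D')|_v$; see \cite{Gross}. It is positive definite on $J(\overline\Q)\otimes\R$ and Galois invariant, and push-forward and pull-back are adjoint for it. We write $\|\cdot\|$ for its norm.

For $P\in X$, let $[P]\in J(\overline\Q)\otimes\R$ be the class of $P-\nu^{-1}j^*(\infty)$. By the Manin--Drinfeld theorem \cite{Drinfeld}, $[P]=0$ when $P$ is a cusp. Hence $\langle P,Q\rangle=\langle[P],[Q]\rangle$. We extend this notation linearly to divisors, and use it on other modular curves as well.

\subsection{Local parameters}

Let $P\in Y$. If $v$ is finite and $|j(P)|_v>1$, write $E_P=\mathbb G_m/q^{\Z}$ over $\overline{L_v}$. If $v$ is infinite, do the same with $q=e^{2\pi i\tau}$ and $\tau$ in the standard fundamental domain. In both cases let $u\in\mathbb G_m$ represent the marked point, and put
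$$
y_v(P)=-\log|q|_v,\qquad \theta_v(P)=\frac{\log|u|_v}{\log|q|_v}\in\R/\Z.
$$
At the other places put $y_v(P)=0$ and $\theta_v(P)=0$. Let $w_v(P)$ be the order of $\theta_v(P)$. When $y_v(P)>0$, this is the width of the corresponding cusp of $X$. We have $y_v(P)=\log^+|j(P)|_v+O_v(1)$, so $\sum_vd_vy_v(P)=h(P)+O(1)$.

An isogeny $E\to E'$ of degree $n$ changes the Faltings height by at most $\frac12\log n$. The comparison of this height with $h(j)$ in \cite{Silverman} gives
\begin{equation}\label{eq:isogeny}
h(j(E'))\ll h(j(E))+\log n+1.
\end{equation}

\begin{lemma}\label{lem:width}
For $P\in Y(\overline\Q)$, we have $\sum_vd_v\,y_v(P)/w_v(P)\ll(h(P)+\log N)/\sqrt N$.
\end{lemma}

\begin{proof}
Let $E'=E_P/\langle P\rangle$. If $y_v>0$, then exactly $N/w_v$ multiples of $P$ are represented by roots of unity, so $E'$ has a uniformization with $-\log|q'|_v=Ny_v/w_v^2$. At an infinite place, the standard fundamental domain maximizes $-\log|q'|_v$. Hence $\log^+|j(E')|_v\ge Ny_v/w_v^2-O_v(1)$ at every place. By \eqref{eq:isogeny}, $\sum_vd_vy_v/w_v^2\ll(h(P)+\log N)/N$. Now apply the Cauchy--Schwarz inequality.
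\end{proof}

\subsection{A spectral bound for the Green function}

The following theorem is the source of the graph expansion used in \cite{LiuFeng}. Any positive constant independent of $N$ would serve in place of $3/16$.

\begin{lemma}[Selberg \cite{Selberg}]\label{lem:selberg}
The spectrum of the hyperbolic Laplacian on the orthogonal complement of the constants in $L^2(\Gamma_1(N)\backslash\mathbb H)$ is contained in $[3/16,\infty)$.
\end{lemma}

Let $v$ be infinite. The surface $Y(\C)$ has area $V=\pi\nu/3$. Let $\varrho$ be its hyperbolic distance and $K_t$ its heat kernel. For $P\ne Q$, define
$$
G_v(P,Q)=2\pi\int_0^\infty\bigl(K_t(P,Q)-V^{-1}\bigr)\,dt.
$$

\begin{lemma}\label{lem:green}
There is an absolute constant $c$ such that
$$
-\frac c\nu\log\bigl(Ny_v(P)y_v(Q)\bigr)\le G_v(P,Q)\le
c\left(1+\log^+\frac1{\varrho(P,Q)}+\frac{y_v(P)}{w_v(P)}+\frac{y_v(Q)}{w_v(Q)}\right).
$$
\end{lemma}

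\begin{proof}
Put $\iota(Q)=1+y_v(Q)/w_v(Q)$. A ball of radius $s\le1$ in $\mathbb H$ contains $O(1+s\iota(Q))$ lifts of $Q$. Indeed, if $y_v(Q)$ is bounded, then the ball contains a bounded number of points of the whole $\SL_2(\Z)$-orbit. Otherwise, after moving one lift into the standard fundamental domain, the other lifts in the ball are its translates by multiples of $w_v(Q)$. By covering, a ball of radius $s\ge1$ contains $O(e^s\iota(Q))$ lifts.

For $t\le1$, the heat kernel of $\mathbb H$ at distance $s$ is $O(t^{-1}e^{-s^2/8t})$ \cite[Section~7.4]{Buser}. Its integral over $0<t\le1$ is thus $O(\log^+(1/s)+e^{-s^2/8})$. Summing over the lifts gives
\begin{equation}\label{eq:short}
K_1(Q,Q)\ll\iota(Q),\qquad \int_0^1K_t(P,Q)\,dt\ll\log^+\frac1{\varrho(P,Q)}+\iota(Q).
\end{equation}
The function $K_{1/2}(P,\cdot)-V^{-1}$ has mean zero and squared norm at most $K_1(P,P)$. The semigroup property and Lemma~\ref{lem:selberg} therefore give
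\begin{equation}\label{eq:long}
|K_t(P,Q)-V^{-1}|\ll e^{-3t/16}\sqrt{\iota(P)\iota(Q)}\qquad(t\ge1).
\end{equation}
The upper bound follows from \eqref{eq:short} and \eqref{eq:long}. For the lower bound, put $T=\frac{16}3\log(V\iota(P)\iota(Q))$. Using $K_t\ge0$ for $t\le T$ and \eqref{eq:long} for $t\ge T$, we get $G_v(P,Q)\ge-2\pi T/V-O(1/V)$.
\end{proof}

If $D$ has degree zero and is supported on $Y$, then $G_v(D,\cdot)$ is harmonic away from its logarithmic singularities on $D$. It is square integrable, so it extends harmonically across the cusps. Thus
\begin{equation}\label{eq:neron}
(D,D')_v=G_v(D,D')
\end{equation}
for disjoint divisors of degree zero on $Y$; compare \cite[Chapter~II]{GZ}. Summing $G_v$ over a fibre of $j$ gives the corresponding function for $\SL_2(\Z)$, namely
\begin{equation}\label{eq:trace}
G_v(P,j^*(t))=-\log|j(P)-t|_v+\psi_v(j(P))+\psi_v(t),
\end{equation}
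where $\psi_v(j(\tau))=-\log(|\Delta(\tau)|(\operatorname{Im}\tau)^6)+c_0$ for an absolute constant $c_0$. To see this, note that the difference of the two sides is harmonic and square integrable in each variable, and hence constant. We have $-O(1)\le\psi_v(t)\le\log^+|t|_v+O(1)$.

\subsection{Finite places}

Let $v$ lie over the prime $p$, and write $N=p^kN'$ with $p\nmid N'$. We use the covering $X(N)\to X$, which is Galois of degree $N$ over $\Q(\zeta_N)$ and unramified over $Y$.

We recall some properties of the regular model of $X(N)$ over $\Z[\zeta_N]$ constructed by Katz and Mazur \cite[Theorems~5.1.1, 10.9.1 and~13.7.6]{KM}. It is finite over the $j$-line. The cusps are disjoint sections, along which the model is smooth with coordinate $q^{1/N}$. If $k=0$, the geometric fibre at $v$ is smooth and irreducible. If $k>0$, it is reduced and has $B=p^{k-1}(p+1)$ irreducible components, permuted transitively by $\SL_2(\Z/N)$, and every component passes through every supersingular point. By the Eichler--Deuring mass formula, the number of supersingular points is $s=(p-1)|\SL_2(\Z/N')|/24$.

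Let $\mathcal X$ be the base change of this model to the valuation ring $\mathcal O_v$ of $L_v$. It is normal because its special fibre is reduced. We use Mumford's intersection numbers on $\mathcal X$ \cite{Mumford61}, which are defined by pulling back to a resolution. They are nonnegative for distinct prime divisors, and they agree with the usual numbers when one divisor is Cartier. We scale them so that $\widetilde P\cdot\operatorname{div}f=-\log|f(\widetilde P)|_v$ for a section $\widetilde P$.

For a section $\widetilde P$, let $\Phi_{\widetilde P}$ be the unique vertical $\Q$-divisor with coefficients summing to zero such that $\widetilde P+\Phi_{\widetilde P}$ has the same intersection number with all components. For distinct $P,Q\in Y$, fix a lift $\widetilde P$ of $P$ and put
$$
i_v(P,Q)=\sum_{\widetilde Q}\widetilde P\cdot\widetilde Q,\qquad
\phi_v(P,Q)=\sum_{\widetilde Q}\Phi_{\widetilde P}\cdot\widetilde Q,\qquad
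G_v=i_v+\phi_v,
$$
where $\widetilde Q$ runs through the $N$ lifts of $Q$. These sums do not depend on $\widetilde P$. They are symmetric, since $\Phi_{\widetilde P}\cdot\widetilde Q=-\Phi_{\widetilde P}\cdot\Phi_{\widetilde Q}$.

Formula \eqref{eq:neron} holds at $v$ by the description of N\'eron's symbol through intersection numbers and its functoriality. The closure of a fibre of $j$ meets all components equally, so it is orthogonal to $\Phi_{\widetilde P}$. The projection formula then gives \eqref{eq:trace} with $\psi_v(t)=\log^+|t|_v$.

\begin{lemma}\label{lem:finite}
We have $i_v(P,Q)\ge0$. If $p\nmid N$, then $\phi_v(P,Q)=0$. If $p\mid N$, then $-8\nu^{-1}\log p\le\phi_v(P,Q)\le O(\log p)$.
\end{lemma}

\begin{proof}
Only the last assertion needs proof. Let $C_1,\ldots,C_B$ be the pull-backs to $\mathcal X$ of the components of the regular model, and put $\kappa=(\log p)/\varphi(p^k)$, where $\varphi$ is Euler's function. Every section meets $\sum C_i$ with intersection number $\kappa$, and $C_i\cdot C_l\ge s\kappa$ for $i\ne l$.

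Write $\Phi_{\widetilde P}=\sum u_lC_l$, and choose $i$ with $u_i$ least. Since $\widetilde P\cdot C_i\ge0$ and $\sum u_l=0$,
$$
\frac\kappa B\ge\Phi_{\widetilde P}\cdot C_i=\sum_l(u_l-u_i)\,C_l\cdot C_i\ge-s\kappa Bu_i.
$$
Hence $-1/(sB^2)\le u_l\le1/(sB)$ for all $l$, and therefore
$$
-\frac{N\kappa}{sB^2}\le\phi_v(P,Q)\le\frac{N\kappa}{sB}.
$$
Finally, $\varphi(p^k)sB^2=N\nu(p^2-1)/(12p)\ge N\nu/8$ and $B\le2N\ll\nu$.
\end{proof}

\subsection{Global inequalities}

Put $\psi(P)=\sum_vd_v\psi_v(j(P))$, so that $-O(1)\le\psi(P)\le h(P)+O(1)$. Represent $[P]$ and $[Q]$ by $P-\nu^{-1}j^*(t)$ and $Q-\nu^{-1}j^*(t')$ for general $t,t'\in\Q$. Then \eqref{eq:neron}, \eqref{eq:trace} and the product formula give
\begin{equation}\label{eq:global}
\langle P,Q\rangle=\frac{\psi(P)+\psi(Q)}\nu-\sum_vd_vG_v(P,Q)\qquad(P\ne Q).
\end{equation}

\begin{proposition}\label{prop:upper}
For distinct $P,Q\in Y(\overline\Q)$,
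$$
\nu\langle P,Q\rangle\le h(P)+h(Q)+O\bigl(\log N+\log(2+h(P)+h(Q))\bigr).
$$
\end{proposition}

\begin{proof}
Insert the lower bounds of Lemmas~\ref{lem:green} and~\ref{lem:finite} into \eqref{eq:global}. By concavity of the logarithm, $\sum_{v\mid\infty}d_v\log y_v(P)\le\log(h(P)+O(1))$, and likewise for $Q$.
\end{proof}

\begin{proposition}\label{prop:diagonal}
For $P\in Y(\overline\Q)$, we have $\langle P,P\rangle\ge h(P)/13-O(\log N)$.
\end{proposition}

\begin{proof}
We may assume that $j(P)\ne0,1728$. The curve $X_0(35)$ has genus $3$, and $j$ has degree $48$ on it. On this fixed curve, $R\mapsto\langle R,R\rangle$ is a Weil height for a divisor of degree $6$. Hence $\langle R,R\rangle=(\frac18+o(1))h(R)$ as $h(R)\to\infty$.

Let $\rho:X\to X_0(35)$ be the natural map. Its fibre through $P$ consists of $\nu/48$ distinct points, all of height $h(P)$. Adjointness and Proposition~\ref{prop:upper} give
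$$
\langle\rho P,\rho P\rangle=\sum_{\rho Q=\rho P}\langle P,Q\rangle
\le\langle P,P\rangle+\frac{h(P)}{24}+O\bigl(\log N+\log(2+h(P))\bigr).
$$
The result follows because $\frac18-\frac1{24}>\frac1{13}$.
\end{proof}

\section{Auxiliary polynomials and Siegel normalization}\label{sec:auxiliary}

It remains to bound $\langle P,Q\rangle$ from below. In Sections~\ref{sec:auxiliary}--\ref{sec:related} we assume that $N\ge576$, and put $r=\lfloor\sqrt N/12\rfloor\ge2$.

For $R\in Y$, choose an equation $y^2=4x^3-g_2x-g_3$ of discriminant $1$ for $E_R$. For nonzero $a\in\Z/N$, let $x_a(R)$ be the $x$-coordinate of $aR$. Another choice of equation multiplies all $x_a(R)$ by the same sixth root of unity.

\subsection{A zero estimate}

\begin{definition}
A pair $(P,Q)$ of distinct points of $Y(\overline\Q)$ is \emph{related} if there are an isogeny $\alpha:E_P\to E_Q$ and a positive integer $b$ such that
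$$
\alpha(P)=bQ,\qquad \deg\alpha\le N/9,\qquad b\le\sqrt N/3.
$$
Otherwise the pair is \emph{unrelated}.
\end{definition}

\begin{lemma}\label{lem:zero}
If $(P,Q)$ is unrelated, then no nonzero polynomial of degree less than $r$ in each of two variables vanishes at $(x_a(P),x_a(Q))$ for all nonzero $a\in\Z/N$.
\end{lemma}

\begin{proof}
Suppose that such a polynomial exists. On the surface $A=E_P\times E_Q$, let $\Theta$ be the sum of the two axes, and let $\Gamma$ be the group of order $N$ generated by $(P,Q)$. The polynomial defines an effective divisor of class $2(r-1)\Theta$ containing $\Gamma\setminus\{0\}$. This divisor has intersection number $4(r-1)$ with $\Theta$. It therefore has an irreducible component $C$ for which $S=C\cap\Gamma$ and $c=C\cdot\Theta$ satisfy
\begin{equation}\label{eq:many}
|S|\ge\frac{c(N-1)}{4(r-1)}\ge\frac{cN}{4r}\ge3c\sqrt N.
\end{equation}

Suppose that $C^2>0$. The group $G$ of translations preserving $C$ is then finite, and $C$ is the pull-back of a curve on $A/G$, so $|G|\le C^2$. For $\gamma\notin G$, the curves $C$ and $C+\gamma$ share at most $C^2$ points. The Hodge index theorem gives $C^2\le c^2/2$. Hence
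$$
|S|^2=\sum_{\gamma\in\Gamma}|S\cap(S+\gamma)|\le|G|N+NC^2\le Nc^2,
$$
contrary to \eqref{eq:many}.

Thus $C^2=0$, and $C$ is a translate of an elliptic curve $E_0\subset A$. By \eqref{eq:many}, the index $e$ of $\Gamma\cap E_0$ in $\Gamma$ satisfies $ec\le\sqrt N/3$. Since $\Gamma$ meets each axis only in $0$, the projections $\pi_1:E_0\to E_P$ and $\pi_2:E_0\to E_Q$ are isogenies, and $\deg\pi_1+\deg\pi_2=c$. As $e(P,Q)\in E_0$, the isogeny $\alpha=e\pi_2\widehat\pi_1$ sends $P$ to $bQ$ with $b=e\deg\pi_1$. Since $b\le ec$ and $\deg\al\le(ec)^2$, the pair is related, a contradiction.
\end{proof}

\subsection{Siegel functions}

We use the following properties of the Siegel functions $\gamma_a$, indexed by nonzero $a\in\Z/N$; see \cite[Chapter~2]{KL}. They are defined up to roots of unity, and $\gamma_a^{12N}$ is a unit on $Y$ that is integral over $\Z[j]$. For $a\ne\pm b$,
\begin{equation}\label{eq:addition}
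x_a-x_b=\frac{\gamma_{a+b}\gamma_{a-b}}{\gamma_a^2\gamma_b^2}
\end{equation}
up to a root of unity. If $y_v(R)>0$ and $aR$ is represented by $u$ with $|q|_v<|u|_v\le1$, then
\begin{equation}\label{eq:product}
|\gamma_a(R)|_v=|q|_v^{\mathbf B(a\theta_v(R))/2}\,|1-u|_v\prod_{k\ge1}\bigl|(1-q^ku)(1-q^k/u)\bigr|_v,
\end{equation}
where $\mathbf B(t)=\pi^{-2}\sum_{k\ge1}k^{-2}\cos2\pi kt$ is the second periodic Bernoulli function. Consequently, at every place,
\begin{equation}\label{eq:siegel}
\log|\gamma_a(R)|_v\le-\tfrac12\mathbf B(a\theta_v(R))\,y_v(R)+O_v(1).
\end{equation}

Define the row vector $\mathbf u_a=\gamma_a^{2r-2}(1,x_a,\ldots,x_a^{r-1})$.

\begin{lemma}\label{lem:minor}
For every set $S$ of $r$ nonzero residues modulo $N$, every place $v$ and every $R\in Y(\overline{L_v})$,
$$
\log\bigl|\det(\mathbf u_a(R))_{a\in S}\bigr|_v\le\frac r{12}y_v(R)+O_v(r^2).
$$
\end{lemma}

\begin{proof}
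The determinant vanishes if two distinct elements of $S$ sum to zero. Otherwise Vandermonde's formula and \eqref{eq:addition} show that it equals $\prod\gamma_{a+b}\gamma_{a-b}$ up to a root of unity, the product being over the $2$-subsets $\{a,b\}$ of $S$. For $\theta=\theta_v(R)$,
$$
\sum_{a,b\in S}\bigl(\mathbf B((a+b)\theta)+\mathbf B((a-b)\theta)\bigr)
=\frac2{\pi^2}\sum_{k\ge1}\frac1{k^2}\Bigl(\sum_{a\in S}\cos2\pi ka\theta\Bigr)^2\ge0.
$$
Each term with $a=b$ is at most $1/3$, so the sum over $2$-subsets is at least $-r/6$. Now use \eqref{eq:siegel}.
\end{proof}

\section{The case of unrelated pairs}\label{sec:unrelated}

We construct a function on $Y$ that vanishes to high order at $P$ and does not vanish at $Q$. It is an interpolation determinant of the kind used in transcendence theory \cite{Laurent}. The upper bound of Proposition~\ref{prop:upper}, applied to its other zeros, then gives a lower bound for $\langle P,Q\rangle$.

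\begin{lemma}\label{lem:function}
Let $(P,Q)$ be unrelated. There is a regular function $F$ on $Y$, defined over $\overline\Q$, such that $F(Q)\ne0$, $\operatorname{ord}_PF\ge2N(r^3-r)$, and
\begin{equation}\label{eq:size}
\log|F(R)|_v\le Nr^2\bigl(y_v(P)+y_v(R)\bigr)+O_v(Nr^3)
\end{equation}
for every place $v$ and every $R\in Y(\overline{L_v})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:zero}, there is a set $S$ of $r^2$ nonzero residues such that
$$
F_0(R)=\det\bigl(\mathbf u_a(P)\otimes\mathbf u_a(R)\bigr)_{a\in S}
$$
is nonzero at $R=Q$. Apart from the Siegel factors, $F_0$ is a homogeneous polynomial in the $x_a(R)$. Thus $F=F_0^{12N}$ is a well-defined regular function on $Y$.

The columns of the matrix correspond to the monomials $x^i(x')^k$ with $0\le i,k<r$. The polynomials $x^i(x'-x)^k$ with $i+k<r$ are linearly independent and lie in the span of these monomials. They can therefore be made to index columns by a constant invertible change of basis. The column indexed by $x^i(x'-x)^k$ vanishes to order at least $k$ at $R=P$. Hence $F_0$ vanishes there to order at least $\sum_{k<r}k(r-k)=(r^3-r)/6$.

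To prove \eqref{eq:size}, we may assume that $F_0(R)\ne0$. Among the vectors $\mathbf u_a(R)$ with $a\in S$, choose $r$ whose determinant $D_R$ has the largest $v$-adic absolute value. By Cramer's rule, all these vectors have coordinates of absolute value at most $1$ in the chosen basis. Define $D_P$ in the same way. Then $F_0(R)$ is $D_P^rD_R^r$ times a determinant of order $r^2$ whose entries have absolute value at most $1$. Lemma~\ref{lem:minor} gives
$$
\log|F_0(R)|_v\le\frac{r^2}{12}\bigl(y_v(P)+y_v(R)\bigr)+O_v(r^3),
$$
as required.
\end{proof}

\begin{proposition}\label{prop:unrelated}
If $(P,Q)$ is unrelated and $H=h(P)+h(Q)+\log N$, then $\langle P,Q\rangle\ge-O(H/\sqrt N+1)$.
\end{proposition}

\begin{proof}
Let $F$ be as in Lemma~\ref{lem:function}, and put $m_R=\operatorname{ord}_RF$ for $R\in Y$. The norm $\Pi(t)=F(j^*(t))$ is a nonzero polynomial in $t$. Its roots are the numbers $j(R)$, each point $R$ contributing multiplicity $m_R$. Letting $|t|_v\to\infty$ in \eqref{eq:size} gives
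$$
\sum_Rm_R=\deg\Pi\le\nu Nr^2.
$$

By the product formula, the sum of the heights of the roots equals $\sum_vd_v\log M_v(\Pi)$, where $M_v$ is the Mahler measure at infinite places and the Gauss norm at finite places. Since $M_v(\Pi)\le\sup_{|t|_v=1}|\Pi(t)|_v$, the bound \eqref{eq:size} also gives
$$
\sum_Rm_Rh(R)\ll\nu N(r^2h(P)+r^3).
$$

The divisor of $F$ is principal and the cusps have class zero, so $\sum_Rm_R[R]=0$. As $m_Q=0$, Proposition~\ref{prop:upper} yields
$$
-m_P\langle P,Q\rangle=\sum_{R\ne P}m_R\langle R,Q\rangle
\le O\Bigl(\frac1\nu\sum_Rm_R\bigl(h(R)+h(Q)+\log N\bigr)\Bigr)
=O\bigl(N(r^2H+r^3)\bigr).
$$
Dividing by $m_P\gg Nr^3$ completes the proof.
\end{proof}

\section{The case of related pairs}\label{sec:related}

Let $(P,Q)$ be a related pair, with $\alpha(P)=bQ$ as in the definition. We bound each $G_v(P,Q)$ from above. If $P$ and $Q$ were very close at $v$, then $\alpha$ would give an approximate endomorphism of degree less than $N$ that kills a point of order $N$.

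\subsection{Finite places}

\begin{lemma}\label{lem:related-finite}
For every finite place $v$,
$$
i_v(P,Q)\le\frac{y_v(P)}{w_v(P)}-\log|bN\deg\alpha|_v.
$$
\end{lemma}

\begin{proof}
We may assume that $i_v(P,Q)>0$. Enlarge $L$ so that $E_P[b]$ is rational and the two curves have good or split multiplicative reduction at $v$.

Suppose first that the reduction is good. Since $35\mid N$, the moduli problem of Drinfeld $\Gamma_1(N)$-structures is represented over $\Z$ by an affine scheme $\operatorname{Spec}\mathcal A$, to which the noncuspidal part of $\mathcal X$ maps \cite[Chapters~3--5]{KM}. Let $\mathfrak a\subseteq\mathcal O_v$ be the nonzero ideal generated by all $f(P)-f(Q)$ with $f\in\mathcal A$, and choose $f$ giving a generator. On the noncuspidal part of $\mathcal X$, the divisor of $f-f(Q)$ is effective and contains every lift of $Q$. Hence
$$
i_v(P,Q)\le-\log|f(P)-f(Q)|_v.
$$
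In particular $\mathfrak a$ is a proper ideal, and it suffices to show that $bN\in\mathfrak a$.

For this it is enough to find a nonzero point $T$ on $E_P$ or $E_Q$ that is killed by $bN$ and reduces to zero modulo $\mathfrak a$. Indeed, its parameter $z\in\mathfrak a$ in the formal group then satisfies $0=[bN](z)\equiv bNz\pmod{z^2}$.

By the definition of $\mathfrak a$, there is an isomorphism $\beta:E_P\to E_Q$ over $\mathcal O_v/\mathfrak a$ with $\beta(P)=Q$. Over this ring, $\alpha-b\beta$ kills $P$. It is either zero or an isogeny \cite[Theorem~2.4.2]{KM}. There are three possibilities.
\begin{itemize}
\item If it is an isogeny, its degree $k$ satisfies $1\le k\le(\sqrt{\deg\alpha}+b)^2<N$. Applying the dual isogeny shows that we may take $T=kP$.
\item If it is zero and $\alpha(E_P[b])\ne0$ in characteristic zero, take for $T$ any nonzero point of $\alpha(E_P[b])$.
\item If it is zero and $\alpha(E_P[b])=0$, then $\deg\alpha=b^2$, and $\alpha=b\beta_0$ for an isomorphism $\beta_0$ reducing to $\beta$. Take $T=\beta_0(P)-Q$. This point is killed by $b$, and it is nonzero because $P\ne Q$ on $Y$.
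\end{itemize}

Now suppose that the reduction is multiplicative. The lifts of $Q$ that meet $\widetilde P$ reduce to the same cusp as $\widetilde P$. They form one orbit under the stabilizer of that cusp in the covering group. This stabilizer has order $N/w$, where $w=w_v(P)$, and it multiplies $q^{1/N}$ by roots of unity. Therefore
$$
i_v(P,Q)=-\log|t_P-t_Q|_v,
$$
where $t_P\ne t_Q$ are the values at $P$ and $Q$ of the coordinate $t=q^{1/w}$ on $X$.

If $|t_P|_v\ne|t_Q|_v$, then $|t_P-t_Q|_v\ge|t_P|_v$. Suppose that $|t_P|_v=|t_Q|_v$. The isogeny $\alpha$ between the two Tate curves gives a relation $q_P^k=q_Q^l$ with $kl=\deg\alpha$, and here $k=l$. Thus $t_Q/t_P$ is a nontrivial root of unity whose order divides $N\deg\alpha$, so $|t_P-t_Q|_v\ge|N\deg\alpha|_v|t_P|_v$. Since $-\log|t_P|_v=y_v(P)/w$, the result follows.
\end{proof}

\subsection{Infinite places}

\begin{lemma}\label{lem:related-infinite}
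For every infinite place $v$, we have $\varrho(P,Q)\gg1/(Ny_v(Q))$.
\end{lemma}

\begin{proof}
We may assume that $\varrho(P,Q)\le1$. Choose lifts $z,z'\in\mathbb H$ of $P,Q$ at distance $\varrho(P,Q)$, where $z$ corresponds to $(\C/(\Z z+\Z),1/N)$. The isogeny $\alpha$ is given by an integer matrix $M$ of determinant $\deg\alpha$ with $z=Mz'$. The equation $\alpha(P)=bQ$ says that the second row of $M$ is congruent to $(0,b)$ modulo $N$. Hence $N$ divides
$$
\det(M-bI)=\deg\alpha-b\operatorname{tr}M+b^2.
$$
Since $M$ moves $z'$ by distance at most $1$, we have $|\operatorname{tr}M|\le2\cosh(1/2)\sqrt{\deg\alpha}\le\sqrt N$. The displayed integer thus has absolute value at most $5N/9$, so it is zero.

It follows that $M$ has rational eigenvalues. After conjugating by an element of $\SL_2(\Z)$ and moving $z,z'$ accordingly, we have
$$
z=(kz'+e)/l,\qquad kl=\deg\alpha,\qquad \operatorname{Im}z'\le y_v(Q)/2\pi,
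$$
with integers $k,l>0$ and $e$. If $k\ne l$, then $\varrho(P,Q)\ge|\log(k/l)|\gg1/N$. If $k=l$, then $e\ne0$ because $P\ne Q$. In that case $z$ and $z'$ have the same imaginary part and $|z-z'|\ge1/N$, which gives the assertion.
\end{proof}

\begin{proposition}\label{prop:related}
If $(P,Q)$ is related and $H=h(P)+h(Q)+\log N$, then $\langle P,Q\rangle\ge-O(H/\sqrt N+\log N)$.
\end{proposition}

\begin{proof}
The upper bounds in Lemmas~\ref{lem:green} and~\ref{lem:finite}, together with Lemmas~\ref{lem:related-finite} and~\ref{lem:related-infinite}, give
$$
\sum_vd_vG_v(P,Q)\le O\Bigl(\log N+\log H+\sum_vd_v\Bigl(\frac{y_v(P)}{w_v(P)}+\frac{y_v(Q)}{w_v(Q)}\Bigr)\Bigr).
$$
By Lemma~\ref{lem:width} and the inequality $\log H\le H/\sqrt N+\log N$, the right-hand side is $O(H/\sqrt N+\log N)$. Since $\psi$ is bounded below, \eqref{eq:global} completes the proof.
\end{proof}

\section{Existence of a polynomial bound}\label{sec:existence}

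\subsection{Almost orthogonality}

\begin{proof}[Proof of Theorem~\ref{thm:orthogonal}]
Proposition~\ref{prop:upper} gives the upper bound, and Proposition~\ref{prop:diagonal} gives the bound for $\langle P,P\rangle$. For $N\ge576$, the lower bound follows from Propositions~\ref{prop:unrelated} and~\ref{prop:related}. On each of the finitely many remaining curves, $\langle R,R\rangle\ll h(R)+1$, so $|\langle P,Q\rangle|\ll H$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A relation among Hecke translates}

For $n\ge1$ and $P\in Y$, let $T_nP=\sum_C(E_P/C,P\bmod C)$, where $C$ runs through the subgroups of order $n$ that meet $\langle P\rangle$ trivially. For $a$ prime to $N$, let $\langle a\rangle P=(E_P,aP)$. These correspondences are defined over $\Q$ and preserve the cusps, so they commute with $P\mapsto[P]$. They induce the usual Hecke and diamond operators on $S_2(\Gamma_1(N))$; see \cite[Chapters~5 and~6]{Diamond} for the standard facts used below.

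Both projections of $T_n$ have degree at most $\sigma(n)$, the sum of the divisors of $n$. The adjoint of $T_n$ for the N\'eron--Tate pairing is its transpose $T_n^t$, which equals $\langle n\rangle^{-1}T_n$ when $\gcd(n,N)=1$. The eigenvalues of $T_n^tT_n$ on $J(\overline\Q)\otimes\R$ occur among its eigenvalues on cusp forms, so they are at most $\sigma(n)^2$. Thus $\|T_n\|=\|T_n^t\|\le\sigma(n)$.

\begin{lemma}[Kato {\cite[Corollary~14.3]{Kato}}, with Shimura \cite{Shimura}]\label{lem:kato}
Let $f$ be a newform of weight $2$ with any level and character, and let $A_f$ be the associated abelian variety over $\Q$. If $L(f,1)\ne0$, then $A_f(\Q)$ is finite.
\end{lemma}

\begin{lemma}\label{lem:relation}
Let $\varepsilon>0$, and let $W$ be a smooth function on $[0,\infty)$ that has compact support and is constant near $0$. For $D\in J(\Q)\otimes\R$ and $M\ge N^{1+\varepsilon}$,
$$
\Bigl\|\sum_{n\ge1}\frac{W(n/M)}nT_nD\Bigr\|\ll_{\varepsilon,W}N^{-10}\|D\|.
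$$
\end{lemma}

\begin{proof}
The operators $T_n$ with $\gcd(n,N)=1$ are normal and commute. In $J(\Q)\otimes\C$ we may therefore write $D$ as an orthogonal sum of $O(N^2)$ nonzero common eigenvectors $D_f$. Here $f$ is a newform of level $N_f\mid N$, and the eigenvalues are its coefficients $a_n(f)$. Since $D_f\ne0$, the group $A_f(\Q)$ is infinite, so $L(f,1)=0$ by Lemma~\ref{lem:kato}.

Let $\widetilde W$ be the Mellin transform of $W$. It decays rapidly on vertical lines, and its only possible pole is a simple one at $0$. For $M'>0$,
$$
\sum_n\frac{a_n(f)}nW(n/M')=\frac1{2\pi i}\int_{\operatorname{Re}s=2}L(f,1+s)\widetilde W(s)(M')^s\,ds.
$$
The integrand is entire because $L(f,1)=0$. Moving the line to $\operatorname{Re}s=-k$ and using the functional equation shows that the sum is $O_{k,W}((N_f/M')^k)$ for every $k\ge2$.

Let $U\in J(\Q)\otimes\C$ have norm $1$, and put $b_n=\langle T_nD_f,U\rangle$. The map $T\mapsto\langle TD_f,U\rangle$ is a linear form on the Hecke algebra, so $\sum b_nq^n$ lies in $S_2(\Gamma_1(N))$. This cusp form has the same eigenvalues as $f$ away from $N$. Hence it equals $\sum_{e\mid N/N_f}c_ef(ez)$ for some $c_e\in\C$.

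The numbers $c_e$ are the coefficients of the Dirichlet series $L(f,s)^{-1}\sum b_nn^{-s}$, and $|b_n|\le\sigma(n)\|D\|$. Thus $|c_e|\le N^{O(1)}\|D\|$, and
$$
\sum_n\frac{b_n}nW(n/M)=\sum_{e\mid N/N_f}\frac{c_e}e\sum_n\frac{a_n(f)}nW(ne/M)\ll_{k,W}N^{O(1)}(N/M)^k\|D\|.
$$
Take $k$ large in terms of $\varepsilon$, and sum over $f$.
\end{proof}

\subsection{An upper bound for the height}

\begin{proposition}\label{prop:height-upper}
Let $0<\varepsilon<1/20$, and let $N$ be a multiple of $35$ that is sufficiently large in terms of $\varepsilon$. Suppose that $P\in Y(\overline\Q)$ has degree $d\le N^{1/4-5\varepsilon}$ over $\Q$ and that $E_P$ has no complex multiplication. Then $h(P)\ll_\varepsilon\sqrt N$.
\end{proposition}

\begin{proof}
In this proof, implied constants may depend on $\varepsilon$. Let $D$ be the sum of the $d$ conjugates of $P$, and put
$$
\widehat h=\langle P,P\rangle,\qquad H=h(P)+\log N,\qquad M=N^{1+\varepsilon}.
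$$
Then $[D]\in J(\Q)\otimes\R$ and $\|[D]\|\le d\,\widehat h^{1/2}$.

For every point $Q$ used below, $E_Q$ is the image of a conjugate of $E_P$ under an isogeny of degree at most $N^3$. Hence $h(Q)\ll H$ by \eqref{eq:isogeny}. By Theorem~\ref{thm:orthogonal}, there is a positive number $\delta\ll H/N^2$ such that all these points $Q\ne P$ satisfy
\begin{equation}\label{eq:two-sided}
0\le\delta-\langle Q,P\rangle\ll H/\sqrt N+\log N.
\end{equation}

For a divisor $Z=\sum z_QQ$ on such points with real coefficients $z_Q\ge0$, define
$$
\mu(Z)=z_P,\qquad I(Z)=\sum_{Q\ne P}z_Q\bigl(\delta-\langle Q,P\rangle\bigr).
$$
The function $I$ is linear and nonnegative, hence monotone, and
\begin{equation}\label{eq:balance}
\langle Z,P\rangle=\mu(Z)\widehat h+\delta\bigl(\deg Z-\mu(Z)\bigr)-I(Z).
\end{equation}
For each power of two $A$ with $1\le A\le2M$, put $I_A=A^{-1}\sum_{A\le a<2A}I(T_aD)$. We show that the sum of the $I_A$ is large, and then bound each $I_A$ in two ways.

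Choose a smooth $W_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The divisor $Z_0=\sum_nn^{-1}W_0(n/M)T_nD$ has $\mu(Z_0)\ge1$, and Lemma~\ref{lem:relation} gives $|\langle Z_0,P\rangle|\le\widehat h/2$. By \eqref{eq:balance},
\begin{equation}\label{eq:total}
\widehat h/2\le I(Z_0)\le\sum_AI_A.
\end{equation}
Since $\sum_{a<2A}\sigma(a)\ll A^2$, the bound \eqref{eq:two-sided} gives the first estimate,
\begin{equation}\label{eq:small}
I_A\ll dA\bigl(H/\sqrt N+\log N\bigr).
\end{equation}

For the second estimate, choose a prime $m\nmid N$ between $N^\varepsilon M/A$ and $2N^\varepsilon M/A$. This is possible because the interval contains $\gg N^\varepsilon/\log N$ primes. Put $M'=mA\asymp N^{1+2\varepsilon}$. Choose a smooth $W_1\ge0$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$, and set
$$
Z_1=T_m^t\sum_n\frac{W_1(n/M')}nT_nD.
$$
Then $\deg Z_1\ll dmM'$. Since $m\le N^2$, Lemma~\ref{lem:relation} gives $|\langle Z_1,P\rangle|\ll N^{-5}\widehat h$.

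For a point $Q$ of $D$, the terms of $T_m^tT_nQ$ correspond to chains $C\subset C'$ of subgroups of $E_Q$, of orders $n$ and $mn$, that meet $\langle Q\rangle$ trivially. The chain contributes the point $(E_Q/C',m^{-1}Q)$.

Let $n=ma$, and let $C_0$ be a subgroup occurring in $T_aQ$. Take for $C'$ the inverse image of $C_0$ under multiplication by $m$, and for $C$ any of the $m+1$ groups strictly between $C_0$ and $C'$. Each of these chains contributes $(E_Q/C_0,Q)$. Thus $T_m^tT_{ma}D\ge(m+1)T_aD$, and monotonicity gives
$$
I(Z_1)\ge\sum_{A\le a<2A}\frac{m+1}{ma}I(T_aD)\ge\frac{I_A}2.
$$

Next we bound $\mu(Z_1)$. A chain contributes $P$ only if $C'$ is the kernel of an isogeny $\alpha:E_Q\to E_P$ with $\alpha(Q)=mP$ and $\deg\alpha\le3mM'$. In the absence of complex multiplication, $\alpha=k\alpha_0$ for a fixed generator $\alpha_0$ of $\operatorname{Hom}(E_Q,E_P)$, and $|k|\le2M'$. Since $mP$ has order $N$, the equation $k\alpha_0(Q)=mP$ determines $k$ modulo $N$.

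For each $Q$ there are thus $O(M'/N)$ choices of $C'$, and for each of these at most $m+1$ choices of $C$. Every chain has weight $O(1/M')$, so $\mu(Z_1)\ll dm/N$. Applying \eqref{eq:balance} to $Z_1$, we obtain the second estimate,
\begin{equation}\label{eq:large}
I_A\ll\frac{dm}N\widehat h+\frac{dmM'}{N^2}H+N^{-5}\widehat h\ll\frac{dN^{4\varepsilon}}A(\widehat h+H).
\end{equation}

In \eqref{eq:total}, use \eqref{eq:small} for $A\le N^{1/4}$ and \eqref{eq:large} for $A>N^{1/4}$. This gives
$$
\widehat h\ll dN^{-1/4+4\varepsilon}(\widehat h+H)+dN^{1/4}\log N\ll N^{-\varepsilon}(\widehat h+H)+\sqrt N.
$$
By Proposition~\ref{prop:diagonal}, $H\ll\widehat h+\log N$. For large $N$ we conclude that $\widehat h\ll\sqrt N$, and hence that $H\ll\sqrt N$.
\end{proof}

\subsection{Torsion subgroups}

The lower bound for the height that we need is of a known type, going back to Masser \cite{Masser}. We recall its proof by the method of Hindry and Silverman \cite{HS}.

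\begin{lemma}\label{lem:height-lower}
If $P\in Y(\overline\Q)$ has degree $d$, then $N\ll d(h(P)+\log N)$.
\end{lemma}

\begin{proof}
Take $L=\Q(P)$, and let $\lambda_v(aP)=-\log|\gamma_a(P)|_v$ be the N\'eron local height on $E_P$. Then $\sum_vd_v\lambda_v(aP)=0$ for $a\ne0$. For distinct multiples $P_1,\ldots,P_k$ of $P$, the inequality of Elkies and of Hindry and Silverman states that
$$
\sum_{i\ne l}\lambda_v(P_i-P_l)\ge-\frac k{12}\log^+|j(P)|_v-O_v(k\log k);
$$
see \cite{HS,BP}.

Fix an infinite place $v_0$, so that $d_{v_0}\ge1/d$. By \eqref{eq:product}, there is an absolute $\eta>0$ such that $\lambda_{v_0}\ge1$ at all nonzero points $s_1+s_2\tau$ with real $|s_1|,|s_2|\le\eta$. The pigeonhole principle gives $k\gg N$ multiples of $P$ whose differences are all of this form. Summing over the places, we obtain $k(k-1)/d\ll k(h(P)+\log N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
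If $E$ has complex multiplication, then $|E(K)_{\tors}|\ll_\varepsilon d^{1+\varepsilon}$ by \cite{CP15}. Suppose that it does not, and write $E(K)_{\tors}\cong\Z/a\times\Z/N_0$ with $a\mid N_0$. Put $N=\operatorname{lcm}(N_0,35)$. The curve $E$ acquires a point of order $N$ over an extension of $K$ of degree at most $24\cdot48$. This gives a point $P\in Y_1(N)$ of degree $d'\le1152d$.

Let $0<\varepsilon<1/20$. If $N$ is large and $d'\le N^{1/4-5\varepsilon}$, then Proposition~\ref{prop:height-upper} and Lemma~\ref{lem:height-lower} give
$$
N\ll d'(h(P)+\log N)\ll_\varepsilon N^{3/4},
$$
which is impossible for large $N$. Hence $N^{1/4-5\varepsilon}\ll_\varepsilon d$. Since $\varepsilon$ is arbitrary, this proves the bound for the exponent $N_0$.

By the Weil pairing, $K$ contains a primitive $a$th root of unity. Thus $\varphi(a)\le d$, and so $a\ll_\varepsilon d^{1+\varepsilon}$. The bound for the order $aN_0$ follows.
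\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:main} settles the polynomial bound conjecture. It shows in particular that every noncuspidal point of $X_1(N)$ has degree $\gg_\varepsilon N^{1/4-\varepsilon}$, for all $N$. We have not optimized the exponent, which comes from balancing \eqref{eq:small} against \eqref{eq:large}, and we have not computed the constants. The stronger bound $O(d\log\log d)$, asked about by Hindry and Silverman \cite{HS}, is not reached by this argument.

The proof depends on a comparison of two sizes. The relation in Lemma~\ref{lem:relation} has length about $N$, and so involves about $N^2$ points, while the upper bound in Theorem~\ref{thm:orthogonal} saves a factor $N^2$. On $X_0(N)$ the relation has the same length but the saving is only about $N$. The method therefore gives no uniform bound for the degrees of rational isogenies.

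Formal immersions at a cusp play no part in the proof. It is natural to ask whether the method extends to Shimura curves, where it would concern the torsion of abelian surfaces with quaternionic multiplication, or to Drinfeld modular curves. For Shimura curves, a substitute for the Siegel functions of Section~\ref{sec:auxiliary} would be needed.

\end{document}
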